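# Substitution–permutation networks with a fixed S-box are t-wise independent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Liu, Tessaro and Vaikuntanathan proposed proving that AES-like ciphers with independent round keys are almost $t$-wise independent. For unmodified networks with a fixed S-box, quantitative bounds were known for $t=2$. We prove them for every $t$, with a number of rounds linear in $t$. With an MDS linear layer and almost any $b$-bit S-box, $O(t)$ rounds suffice for $t\le 2^{b/7}$, which is optimal. For secret random S-boxes we pass the birthday bound $t=2^{b/2}$. The starting point is a cancellation argument from He and Qian's central limit theorem for randomized orthogonal arrays.

## 1. Introduction

Let $\Sigma=\mathbb F_2^b$ with $b\ge4$, and let $X=\Sigma^k$ with $k\ge2$. Put $q=2^b$, $n=bk$ and $Q=2^n$. The $k$ coordinates of a point of $X$ are its *words*. Logarithms are binary.

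Fix a permutation $S$ of $\Sigma$, the *S-box*, and an invertible linear map $L$ of $X$. Let $\hat S$ apply $S$ to every word, and write $\tau_K(x)=x+K$. The $r$-round *substitution–permutation network* (SPN) is
$$\tau_{K_r}L\hat S\,\tau_{K_{r-1}}\cdots L\hat S\,\tau_{K_0},$$
with independent uniform keys $K_i\in X$.

The map $L$ is *MDS* if any $k$ of the $2k$ words of $(x,Lx)$ determine $x$. In that case $L^{-1}$ is also MDS. The *inverse S-box* is $\iota(x)=x^{q-2}$ on $\mathbb F_q$. The AES S-box is $\iota$ followed by an affine bijection.

Let $\Omega$ be the set of $t$-tuples of distinct points of $X$. A random permutation of $X$ is *$(t,\varepsilon)$-independent* if the image of every fixed tuple in $\Omega$ is within $\ell^1$ distance $\varepsilon$ of uniform on $\Omega$.

### Previous results

* Liu, Tessaro and Vaikuntanathan [LTV] proved almost pairwise independence for SPNs with the inverse S-box, including AES. Beyne, Leander and Schütt [BLS] obtained much stronger pairwise bounds using singular values.
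* For general $t$, [LTV] treated key-alternating ciphers whose round functions are random permutations of the whole block.
* Liu, Pelecanos, Tessaro and Vaikuntanathan [LPTV1] treated MDS networks in which all S-boxes are independent, uniform and secret. They obtained error $2^{-\Theta(n)}$ in $O(\min\{k,\log t\})$ rounds, for $t$ almost as large as $q^{1/2}$.
* The same authors [LPTV2] reached $t$ up to about $q^{1/2}$ with the inverse S-box, for a "censored" cipher from which most linear layers are removed.

To my knowledge, no polynomial round bound was known for an uncensored SPN with a fixed S-box for any $t\ge3$.

### New results

Permutations of $\Sigma$ act diagonally on $\ell^2(\Sigma^t)$. Let $p$ be the average of the translations and $\pi$ the average of the even permutations. Define
$$\lambda_t(S)=\|pSp(1-\pi)\|.$$
For $t\le q-2$, this is the second singular value of one keyed S-box acting on distinct $t$-tuples. It is nondecreasing in $t$ and constant for $t\ge q$. Write $\lambda_*=\lambda_q$. Composing $S$ with an affine bijection changes none of these numbers.

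**Theorem 1 (fixed S-box).** For each $\delta>0$ there are $c>0$ and $q_0$ with the following property. Suppose that
$$q\ge q_0,\qquad L\text{ is MDS},\qquad 2\le t\le q^{k/(k+1)-\delta}.\tag{1}$$
If $\Lambda=\max\{\lambda_t(S),1/q\}<1$, then the SPN is $(t,\varepsilon)$-independent after
$$2\left\lceil\frac{nt+\log(1/\varepsilon)}{ck\log(1/\Lambda)}\right\rceil\text{ rounds.}$$

**Theorem 2 (S-box estimates).**

(a) For large $q$ and $t=\lfloor q^{1/7}\rfloor$, all but a fraction $q^{-t}$ of the S-boxes satisfy $\lambda_t(S)\le q^{-1/20}$.

(b) For $b\ge5$, we have $\lambda_3(\iota)\le q^{-1/2}+3/q$ and $\lambda_*(\iota)\le1-1/(41q)$.

Taking $\delta=1/2$ in Theorem 1 gives the following, with absolute implied constants.

**Corollary.** Let $q$ be large. For almost every fixed public S-box, every MDS layer and every $t\le q^{1/7}$, the SPN is $(t,2^{-n})$-independent after $O(t)$ rounds. With the inverse S-box and any MDS layer, it is $(3,2^{-n})$-independent after $O(1)$ rounds.

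The order $t$ is optimal. There are only $Q^{r+1}$ keys, so $r\ge t-1$ is necessary.

**Theorem 3 (secret S-boxes).** Under (1), the network with independent uniform secret S-boxes is $(t,2^{-n})$-independent after $O_\delta(\log\min\{k,t\})$ rounds.

This improves both the range of $t$ and the round count in [LPTV1]. Counting keys shows that $t=O(rq)$ is necessary, so the exponent of $q$ is optimal as $k\to\infty$.

The last theorem removes the restriction on $t$ and the MDS hypothesis, at a polynomial cost. For a linear map $M$, let $M_{ji}$ be its block from word $i$ to word $j$. The *word graph* has an edge $i\to i'$, for $i\ne i'$, if for $M=L$ or $M=L^{-1}$ some $j$ satisfies $M_{ji}\neq0$ and $(M^{-1})_{i'j}\ne0$. Let $D$ be its directed diameter.

MDS layers have $D=1$. In AES, edges join the bytes of each column and the bytes of each ShiftRows diagonal. Every column meets every diagonal, so $D=2$.

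**Theorem 4 (all $t$).** Suppose $D<\infty$ and $\lambda_*(S)<1$. For every $2\le t\le2^n-2$, the SPN is $(t,\varepsilon)$-independent after
$$O\!\left(\frac{D^4n^3\,(nt+\log(1/\varepsilon))}{1-\lambda_*(S)}\right)\text{ rounds.}$$
Moreover, AES with independent round keys is $(t,2^{-128})$-independent after $2^{67}t$ rounds, for all $2\le t\le2^{30}$.

For the inverse S-box with $5\le b=O(\log n)$, this gives error $2^{-n}$ in $t\cdot\mathrm{poly}(n)$ rounds. The explicit AES constant is far from practical. Nothing here concerns ten-round AES or its key schedule.

### The idea

If $L$ is MDS, the rows $(x,Lx)$ form an orthogonal array of strength $k$. Placing random S-boxes on both sides of $L$ permutes the levels of each column independently. The result is exactly a randomized orthogonal array.

He and Qian [HQ] study such arrays by conditioning on earlier points. The conditional density of the next point is governed by its coincidences with those points. In an analysis-of-variance expansion, the low-order terms cancel, and each coordinate of a surviving term costs the small probability of a coincidence.

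Lemma 5 makes this principle quantitative for a growing number of points. It yields Theorem 3 and, by operator interpolation, Theorem 1. Theorem 2(a) is a moment computation in which terms without coincidences again cancel. Theorem 4 combines the operator setup with a separate commutator argument.

## 2. Notation

A permutation $g$ acts on $\ell^2(X^t)=\ell^2(\Sigma^t)^{\otimes k}$ by $ge_x=e_{gx}$. The *operator* of a random permutation is its expectation. On $\Omega$ this is a doubly stochastic matrix $A$, whose column $x$ is the law of the image of $x$.

Let $u$ be the uniform law on $\Omega$, and let $J$ be the matrix all of whose columns equal $u$. Let $H$ be the space of functions on $\Omega$ with sum zero. Every linear combination of permutations of $X$ preserves $H$. Put
$$\Delta(A)=\max_{x\in\Omega}\|Ae_x-u\|_1 .$$

We use four elementary facts.

* $\Delta$ is submultiplicative, since $(A-J)(A'-J)=AA'-J$.
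* Every entry of $A-J$ is at most $\|A\|_H$ in absolute value. Hence $\Delta(A)\le Q^t\|A\|_H$.
* The law $u$ is within $\ell^1$ distance $t^2/Q$ of uniform on $X^t$.
* (Schur test.) The squared norm of a matrix is at most its largest absolute row sum times its largest absolute column sum.

The operators $p$ and $\pi$ are orthogonal projections with $p\pi=\pi$, and $\pi$ commutes with every permutation of $\Sigma$. For $t\le q-2$, $\pi$ is also the average over all permutations of $\Sigma$.

Key addition has operator $p^{\otimes k}$, which commutes with $L$. Therefore the $r$-round SPN has operator
$$(LB)^r,\qquad B=(pSp)^{\otimes k}.\tag{2}$$

## 3. Orthogonal-array cancellation and Theorem 3

Assume (1) in Sections 3 and 4, and put $\rho=t/q$. For $0\le\mu\le1$, let
$$N_\mu=(\pi+\mu(1-\pi))^{\otimes k}.$$
This is the operator of a layer of $k$ independent boxes. Each box is *frozen*, meaning set to the identity, with probability $\mu$. Otherwise it is a uniform permutation.

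Fix $\mu\le1/q$. A *step* is a random permutation $g'Lg$, where $g$ and $g'$ are independent layers of this kind. Its operator is $W=N_\mu LN_\mu$. Successive steps are independent and may use different MDS maps. In particular, $W^{\mathsf T}$ is also the operator of a step.

Let $x\in\Omega$, $i\in[t]$ and $I\subseteq[t]$. Word $l$ of $x_i$ is *covered by $I$* if $x_{i,l}=x_{j,l}$ for some $j\in I\setminus\{i\}$. Otherwise it is *fresh*. Let $\operatorname{cov}(x;i,I)$ be the number of covered words.

**Lemma 5.** Suppose $i\notin I$ and $x_i$ has $f$ fresh words with respect to $I$. Let $y$ be the image of $x$ under one step. Then
$$\|\mathrm{Law}(y_I,y_i)-\mathrm{Law}(y_I)\otimes\mathrm{Unif}(X)\|_1\le32^k\rho^f.$$

*Proof.* Condition on which boxes are frozen, and on $gx_j$ and $y_j$ for all $j\in I$. The $2k$ boxes remain independent. Each is uniform among the permutations extending a known partial map. If that map has domain of size $\alpha q$, then
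$$\alpha\le\mathbf 1[\text{frozen}]+(t-1)/q.\tag{3}$$

Write the one-point transition matrix of the box as $U+R$, where all entries of $U$ equal $1/q$. The rows and columns of $R$ sum to zero. Column $z$ of $R$ has $\ell^1$ norm at most $2$, and at most $2\alpha$ if $z$ lies outside the known domain. Its average norm over $z$ is therefore at most $4\alpha$.

Use the notation $R_l,\alpha_l$ for the boxes of $g$ and $R'_l,\alpha'_l$ for those of $g'$. Let $F$ be the set of fresh words. For $l\in F$, column $x_{i,l}$ of $R_l$ has norm at most $2\alpha_l$. This includes the frozen case, where $\alpha_l=1$.

The conditional law of $y_i$ is
$$\Big(\bigotimes_l(U+R'_l)\Big)\,L\,\Big(\bigotimes_l(U+R_l)\Big)e_{x_i}.$$
Expand it into $4^k$ terms, indexed by the sets $V,V'\subseteq[k]$ at which $R$ and $R'$ are chosen. The term with $V=V'=\emptyset$ is the uniform law.

In any term, the state $z$ entering $L$ has a signed measure on the words in $V$ and is uniform on the other words. By the MDS property, for each fixed value of $z_V$, any $k-|V|$ words of $Lz$ are independent and uniform.

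It follows that terms with $0<|V|+|V'|\le k$ vanish. If $V'\ne\emptyset$, the matrices $R'_l$ are applied to a uniform input. If $V'=\emptyset$, the signed measure has total mass zero.

If $|V|+|V'|>k$, fix $V''\subseteq V'$ of size $k-|V|$. The term has $\ell^1$ norm at most
$$2^{|V|}4^{|V'|}\prod_{l\in V\cap F}\alpha_l\prod_{l\in V''}\alpha'_l .$$
These products have $|V\cap F|+k-|V|\ge f$ factors. The right sides of (3) are independent and have means at most $\rho$. So the expected norm of the term is at most $8^k\rho^f$. Summing over the terms proves the lemma. ∎

Let $f_i$ be the number of fresh words of $x_i$ with respect to $\{1,\dots,i-1\}$. Applying the lemma to one point at a time gives
$$\|We_x-u\|_1\le32^k\sum_{i=1}^t\rho^{f_i}+t^2/Q.\tag{4}$$

We create fresh words by a doubling argument, in the spirit of the analysis of coincidence patterns in [LPTV1]. Let $m=\lceil\log t\rceil$. For $0\le j\le m$, let $\mathcal P_j$ partition $[t]$ into consecutive intervals of length $2^j$, the last possibly shorter.

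Call $x$ *$j$-good* if $\operatorname{cov}(x;i,I)\le k/2$ for all $i\in[t]$ and $I\in\mathcal P_j$. Let $\operatorname{lev}(x)$ be the largest such $j$, or $-1$ if there is none. Put
$$\eta=4t^2\,32^k\rho^{k/4}.$$

**Lemma 6.** Let $y$ be the image of $x\in\Omega$ under one step.

(a) With probability at least $1-\eta$, $\operatorname{lev}(y)\ge\min\{\operatorname{lev}(x)+1,m\}$.

(b) If $\operatorname{lev}(x)=m$, then $\|We_x-u\|_1\le\eta$.

(c) $u(\operatorname{lev}<m)\le\eta$.

*Proof.* An independent uniform point has more than $a$ covered words with probability at most $2^k\rho^a$. Thus $u(\operatorname{lev}<m)\le t2^k\rho^{k/2}+t^2/Q$, which gives (c). Part (b) follows from (4).

For (a), suppose $\operatorname{cov}(x;i,I)\le k/2$. Lemma 5, applied to $I\setminus\{i\}$, gives
$$\Pr[\operatorname{cov}(y;i,I)>k/4]\le32^k\rho^{k/2}+2^k\rho^{k/4}\le\eta/t^2.\tag{5}$$
If $\operatorname{lev}(x)=j\ge0$, take a union bound over the at most $t^2$ pairs $(i,I)$ with $I\in\mathcal P_j$. For $j<m$, each interval of $\mathcal P_{j+1}$ is a union of at most two intervals of $\mathcal P_j$. So $y$ is $\min\{j+1,m\}$-good with probability at least $1-\eta$.

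If $\operatorname{lev}(x)=-1$, apply (5) to the pairs of points that agree in at most $k/2$ words. Any other pair agrees in more than $k/2$ words before $L$. By the MDS property it agrees in fewer than $k/2$ words afterwards. So $y$ is $0$-good with probability at least $1-\eta$. ∎

**Proposition 7.** There is $r_0=O_\delta(\log\min\{k,t\})$ such that every product of at least $r_0$ steps has $\Delta\le1/Q$.

*Proof.* By Lemma 6, any $m+2$ steps have $\Delta\le(2m+3)\eta$. Apply this first to tuples of length $s=\min\{t,k+1\}$. Since $s\le k+1$ and $s/q\le q^{-\delta}$, the bound is at most $C^kq^{-\delta k/4}$ for an absolute constant $C$. For large $q_0$ this is at most $q^{-\delta k/5}$. Repeating $\lceil5/\delta\rceil$ times gives $(s,1/Q)$-independence.

Let $x$ be the image of a fixed $t$-tuple after these steps. Fix $i$ and $V\subseteq[k]$. We bound the probability that all words of $x_i$ in $V$ are covered by earlier points.

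There are at most $t^{|V|}$ ways to choose a covering point for each word. Each choice defines an event involving at most $s$ points. That event has probability at most
$$\frac{q^{k-|V|}}{Q-t}+\frac1Q\le3q^{-|V|}.$$
Consequently
$$\mathbb E\rho^{f_i}\le\sum_V\rho^{k-|V|}\cdot3\rho^{|V|}=3\cdot2^k\rho^k.$$
By (4), one more step gives
$$\Delta\le3t\,64^k\rho^k+t^2/Q\le4\cdot64^k\,t^{k+1}q^{-k}\le q^{-\delta k/2}.$$
Repeat the whole sequence $\lceil2/\delta\rceil$ times. ∎

**Theorem 3** is the case $\mu=0$, since two adjacent uniform layers merge into one.

## 4. Proof of Theorem 1

Applying Lemma 6 in both time directions removes the logarithm from the spectral bound.

**Proposition 8.** There is $c=c(\delta)>0$ such that $\|W\|_H\le q^{-ck}$.

*Proof.* Suppose first that $k<16/\delta$, so that $r_0=O_\delta(1)$. Apply Proposition 7 and the Schur test to the symmetric matrix $(W^{\mathsf T}W)^{r_0}-J$. This gives $\|W\|_H^{2r_0}\le q^{-k}$.

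Now let $k\ge16/\delta$. Index columns by $x$ and rows by $y$. Write $W-J=W_1+W_2+W_3-W_4$ as follows.

* $W_1$ keeps the entries of $W$ with $\operatorname{lev}(y)\le\operatorname{lev}(x)<m$. Its column sums are at most $\eta$ by Lemma 6(a).
* $W_2$ keeps the entries of $W$ with $\operatorname{lev}(y)>\operatorname{lev}(x)$. Its row sums are at most $\eta$ by Lemma 6(a) applied to $W^{\mathsf T}$.
* $W_3$ keeps the columns of $W-J$ with $\operatorname{lev}(x)=m$. Its absolute column sums are at most $\eta$ by Lemma 6(b).
* $W_4$ keeps the columns of $J$ with $\operatorname{lev}(x)<m$. Its row sums are at most $\eta$ by Lemma 6(c).

The absolute sums in the other direction are at most $1,1,2,1$ respectively. For large $q_0$, the Schur test gives
$$\|W\|_H\le5\sqrt\eta\le10\cdot6^kq^{1-\delta k/8}\le q^{-\delta k/20}.\qquad∎$$

We now compare the fixed S-box with a partly frozen random one. Write $pSp=\pi+B'$, where $\pi B'=B'\pi=0$ and $\|B'\|\le\Lambda$. Then $C=(\pi+B'/\Lambda)^{\otimes k}$ is a contraction preserving $H$, and
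$$B=CN_\Lambda=N_\Lambda C.$$
Hence $\|BLB\|_H\le\|N_\Lambda LN_\Lambda\|_H$.

Write $\Lambda=q^{-\theta}$ with $0<\theta\le1$. Then $N_\Lambda=(N_{1/q})^\theta$. The Cordes inequality [Bh, Theorem IX.2.1] states that
$$\|A^\theta A'^\theta\|\le\|AA'\|^\theta$$
for positive semidefinite $A,A'$ and $0\le\theta\le1$. Apply it on $H$ with $A=N_{1/q}$ and $A'=LAL^{-1}$. Proposition 8 gives
$$\|BLB\|_H\le\|N_{1/q}LN_{1/q}\|_H^\theta\le\Lambda^{ck}.$$
By (2), $r$ rounds have $\Delta\le Q^t\Lambda^{ck\lfloor r/2\rfloor}$. This proves Theorem 1. ∎

## 5. Proof of Theorem 2

### 5.1 Almost every S-box

For uniform $S$ and even $h$ with $ht\le q$, we prove
$$\mathbb E\,\lambda_t(S)^h\le q^t\big(4h^2t/\sqrt q\big)^h.\tag{6}$$
Take $t=\lfloor q^{1/7}\rfloor$ and $h=100t$. For large $q$, the right side is at most $q^{-0.06h}$. Markov's inequality then gives $\Pr[\lambda_t>q^{-1/20}]\le q^{-t}$, which is part (a).

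**The trace.** Let $w$ be a product of $h$ stages, alternately $S$ and $S^{-1}$, with independent uniform translations before, between and after them. Take the trace of $(pS^{-1}pSp)^{h/2}$ on the $(q)_t$ distinct tuples of $\Sigma^t$. This gives
$$\mathbb E\lambda_t^h\le\sum_{z_0}\big(\Pr[wz_0=z_0]-1/(q)_t\big).$$

For $Y\subseteq[h]$, define $w_Y$ by replacing the stages outside $Y$ with independent uniform permutations. Then $w_Y$ is uniform unless $Y=[h]$. So the summand for $z_0$ equals
$$\sum_{Y\subseteq[h]}(-1)^{h-|Y|}\Pr[w_Yz_0=z_0].\tag{7}$$

**A coupling.** Take independent uniform elements $a_s,a'_s\in\Sigma$ and independent uniform orderings $\sigma_s$ of $\Sigma$. At stage $s$, the *inputs* are the entries of $z_{s-1}+a_s$. The *list* consists of the first $ht$ entries of $\sigma_s$, each shifted by $a'_s$.

* If $s\notin Y$, output the first $t$ list entries.
* If $s\in Y$, consult an initially empty table for $S$, read in the direction of the stage. Known inputs receive their recorded values. New inputs receive, in order, the first list entries not yet used on the output side. Record these new pairs.

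The list is long enough because the table has at most $ht$ pairs. Let $z_s$ be the output tuple plus $a'_s$.

The shifted orderings and the effective keys $a_1,a'_1+a_2,\dots,a'_h+a_{h+1}$ are independent and uniform. Thus $z_h+a_{h+1}$ has the law of $w_Yz_0$.

**Cancellation.** The *footprint* $F_s$ consists of the inputs and the list of stage $s$. Both ends of each table pair lie in the footprint of the stage that created it. Call a stage *isolated* if its footprint meets no other footprint.

An isolated stage outputs its first $t$ list entries, whether or not it belongs to $Y$. Any pairs it records affect no later stage. Toggling its membership in $Y$ therefore changes no footprint and does not change the final tuple.

So toggling the first isolated stage is a sign-reversing involution in (7). Hence (7) is at most
$$\sum_Y\Pr[\text{no stage is isolated in the run for }Y].\tag{8}$$

**Counting coincidences.** Fix $Y$ and the orderings, and regard the $a_s,a'_s$ as variables. The footprints have at most $M=2h^2t$ entries in total. At each stage, test every new entry for equality with every entry of the earlier footprints, in a fixed order.

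These at most $M^2$ tests determine all table operations. Given the previous answers, each entry is a known constant plus a known $\mathbb F_2$-combination of the variables. Each test is therefore an affine equation. Every entry of $F_s$ contains exactly one of $a_s$ and $a'_s$.

Suppose that stage $s'<s$ is isolated among the first $s-1$ stages. Then $z_{s'}$ consists of constants, because $a'_{s'}$ cancels. Also, no table pair created at stage $s'$ has been retrieved. By induction over the intervening stages, $a_{s'}$ and $a'_{s'}$ occur in none of $F_1,\dots,F_s$ except $F_{s'}$. They occur in no successful test before stage $s$.

Now suppose that $F_s$ meets an earlier footprint, and that exactly $j$ of the footprints it meets were isolated until then. The number of nonisolated stages grows by $j+1$.

If $j>0$, we obtain $j$ successful equations, each containing its own previously unused variable. If $j=0$, we obtain one containing the new variable $a_s$ or $a'_s$. Thus the rank of the successful equations grows by at least $\max\{j,1\}\ge(j+1)/2$. If no stage is isolated at the end, this rank is at least $h/2$.

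Specify the positions of the first $h/2$ successful tests that increase the rank. There are at most $M^h$ choices. These positions determine every answer up to the last of them. Indeed, a test whose linear part is independent of earlier successes succeeds exactly when its position is specified. The answer to any other test is forced by the earlier successes.

Each choice therefore determines $h/2$ independent affine equations, which hold with probability $q^{-h/2}$. So (8) is at most $(2M/\sqrt q)^h$. Summing over $z_0$ proves (6). ∎

### 5.2 The inverse S-box

**Triples.** Modulo translations, describe the triple $(x,x+\alpha,x+\beta)$ by the pair $(1/\alpha,1/\beta)$ of distinct nonzero elements. If $x\notin\{0,\alpha,\beta\}$, inverting the triple acts on both entries of this pair by
$$g_x(z)=x^2z+x.$$

Consider $T=q^{-1}\sum_{x\ne0}g_x$ on all ordered pairs of distinct field elements. This is the regular representation of the affine group. Its nontrivial one-dimensional representations annihilate $T$, because $x^2$ runs over $\mathbb F_q^*$.

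The remaining nontrivial irreducible representation has basis $\psi_\xi(z)=(-1)^{\operatorname{Tr}(\xi z)}$, $\xi\ne0$. With $\xi'=\xi x^2$, we have
$$\psi_\xi\circ g_x=(-1)^{\operatorname{Tr}(\xi\xi')}\psi_{\xi'}.$$
In this representation, $T$ is $1/q$ times a submatrix of a $q\times q$ Hadamard matrix. So $T$ has norm at most $q^{-1/2}$ on functions of sum zero.

The compression of $T$ to pairs with nonzero entries accounts exactly for the transitions of $p\iota p$ with $x\notin\{0,\alpha,\beta\}$. The other transitions form a nonnegative matrix with column sums $3/q$. That matrix is symmetric, because $\iota$ is an involution preserving the set of triples that contain $0$. Hence $\lambda_3\le q^{-1/2}+3/q$.

**All tuples.** As in the work of Carlitz and Zieve [Z] (see also [LPTV2]), $(\tau_1\iota)^3$ is the transposition $(0\ 1)$.

For $q\ge32$, we have $\lambda_2^3\le\lambda_3^3<1/(q-1)$. So three steps of the chain on the $q-1$ nonzero differences connect any two differences. By conjugation, every transposition is a product of translations and exactly nine inversions.

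Let $\lambda=\lambda_*(\iota)$, which we may assume is positive. The operator $p\iota p$ is self-adjoint. It therefore has a unit eigenvector $v$ with eigenvalue $\pm\lambda$ such that $pv=v$ and $\pi v=0$. Then $\|\iota v\mp v\|^2=2(1-\lambda)$.

By the triangle inequality, every transposition $\sigma$ satisfies $\|\sigma v\mp v\|^2\le162(1-\lambda)$. Equivalently,
$$\pm\langle v,\sigma v\rangle\ge1-81(1-\lambda).$$
Outside the trivial and sign representations, the average of all transpositions has norm at most $1-2/(q-1)$ [DS]. Hence $1-\lambda\ge2/(81q)\ge1/(41q)$. ∎

## 6. Proof of Theorem 4

Let $G=\operatorname{Alt}(\Sigma)^k$. Since $b\ge4$, this group contains every wordwise invertible linear map and every three-bit gate within one word. A *CNOT* is a gate that adds one bit to another.

**Lemma 9.** Suppose that $M\in\{L,L^{-1}\}$ gives the edge $i\to i'$. Then every CNOT from word $i$ to word $i'$ is a product of at most 12 elements of $G\cup M^{-1}GM$.

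*Proof.* For a vector $v$ and a linear functional $\psi$ with $\psi(v)=0$, put $T(v,\psi)x=x+\psi(x)v$. We use the standard commutator identity
$$[T(v,\varphi),T(w,\psi)]=T(v,\psi)\qquad\text{if }\varphi(w)=1,\ \psi(v)=0.$$

Let $j$ witness the edge. Choose $w$ in word $i$ with $(Mw)_j\neq0$. At least $q/2$ vectors $z'$ in word $j$ satisfy $(M^{-1}z')_{i'}\ne0$. Choose one different from $(Mw)_j$, and put $z=M^{-1}z'$.

Distinct nonzero binary vectors are linearly independent. So there is a functional $\varphi$, depending only on $(Mx)_j$, with $\varphi(w)=1$ and $\varphi(z)=0$. Then $T(z,\varphi)\in M^{-1}GM$.

Choose a nonzero functional $\psi$ of word $i$ that vanishes on $w$ and $z$. Choose a functional $\chi$ of word $i'$ with $\chi(z)=1$, and a nonzero $v$ in word $i'$ with $\chi(v)=0$. Then
$$T(v,\psi)=\big[T(v,\chi),[T(z,\varphi),T(w,\psi)]\big]$$
is a product of 10 permitted elements. Conjugating by a wordwise linear map gives the desired CNOT. ∎

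### 6.1 The gap of three rounds

Say that $A$ *moves $v$ by* $\|Av-v\|$. This quantity is subadditive over products of contractions.

Put $\lambda=\lambda_*(S)$, and let $\Pi=\pi^{\otimes k}$ be the average over $G$. The operator $B$ commutes with $\Pi$. It equals $\hat S$ on the range of $\Pi$ and has norm at most $\lambda$ on the kernel. Hence
$$\|v\|^2-\|Bv\|^2\ge(1-\lambda)\|(1-\Pi)v\|^2.\tag{9}$$

Write $\|(LB)^3\|_H^2=1-\gamma$, and let the unit vector $v_1\in H$ attain this norm. Set
$$v_2=LBv_1,\qquad w=Bv_2,\qquad v_3=Lw,\qquad e=\sqrt{\gamma/(1-\lambda)}.$$
Then $\|w\|^2\ge1-\gamma$, and (9) gives $\|(1-\Pi)v_i\|\le e$ for $i=1,2,3$. So every element of $G$ moves each $v_i$ and each $Bv_i$ by at most $2e$. Also $\|w-\hat Sv_2\|\le2e$.

Let $\kappa$ be a CNOT along an edge of the word graph. If the edge comes from $L$, note that elements of $G\cup L^{-1}GL$ move $w$ by at most $2e$. By Lemma 9, $\kappa$ moves $w$ by at most $24e$.

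If the edge comes from $L^{-1}$, the same argument shows that $\kappa$ moves $v_2$ by at most $24e$. To transfer this to $w$, choose a wordwise permutation $\sigma$ that commutes with $\kappa$ and whose components all have the parity of $S$.

For even $S$, take $\sigma$ to be the identity. For odd $S$, take one transposition in each word. In the control word, swap two values with the same control bit. In the target word, swap two values that differ only in the target bit. The other transpositions are arbitrary.

Now $\hat S=\sigma g$ with $g\in G$, so $\hat S^{-1}\kappa\hat S=g^{-1}\kappa g$. Thus $\kappa$ moves $\hat Sv_2$ by at most $28e$, and it moves $w$ by at most $32e$.

For distinct bits, the commutator of the CNOTs $x\to y$ and $y\to z$ is the CNOT $x\to z$. By induction, a CNOT between words at distance at most $2^j$ moves $w$ by at most $32\cdot4^je$.

A swap of two bits is a product of three CNOTs, and at most two swaps bring any three bits into one word. So every three-bit gate is a product of at most 12 CNOTs and one element of $G$. It therefore moves $w$ by at most
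$$d=O(D^2e),\qquad\text{where we may take }d=1538e\text{ if }D=2.\tag{10}$$

We now use the following theorem of Chen, Haah, Haferkamp, Liu, Metger and Tan [CHH+, Theorem 1.1].

> For all $n\ge4$ and $t\ge1$, the operator on $t$-tuples of a uniformly random reversible three-bit gate is within $1-\Omega(n^{-3})$, in operator norm, of the average over $\operatorname{Alt}(2^n)$.

That average vanishes on $H$ when $t\le2^n-2$. Averaging $\|gw-w\|^2$ over gates $g$ gives $d^2\ge\Omega(n^{-3})(1-\gamma)$. Hence
$$\gamma=\Omega\big((1-\lambda)D^{-4}n^{-3}\big).$$
The first assertion of Theorem 4 follows, because $r$ rounds have
$$\Delta\le Q^t(1-\gamma)^{\lfloor r/3\rfloor/2}.\tag{11}$$

### 6.2 An explicit bound for AES

For explicit constants we replace the cited theorem by the next lemma. Its proof adapts the relative property (T) arguments of Shalom [Sh] and Kassabov [K].

**Lemma 10.** Suppose that every three-bit gate moves $w$ by at most $d$. Let $z_1,\dots,z_{64},y,y'$ be distinct bits. Then the average of the maps $y\mapsto y+f(z)$, over all Boolean functions $f$, moves $w$ by at most $62d$.

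*Proof.* The maps $(y,y')\mapsto(y+f(z),y'+f'(z))$ form an abelian group. Its characters are pairs $(\alpha,\beta)$ of linear functionals on Boolean functions. For a set $E$ of characters, let $\nu(E)$ be the norm of the component of $w$ in those characters.

The gate $y\mapsto y+z_iy'$ normalizes the group. It sends $(\alpha,\beta)$ to $(\alpha,\beta+z_i\alpha)$, where $(z_i\alpha)(f)=\alpha(z_if)$. Likewise $y\mapsto y+y'$ sends $(\alpha,\beta)$ to $(\alpha,\beta+\alpha)$. For each such gate $g$, we have $\nu(E)\le\nu(gE)+d$.

Let $\deg\alpha$ be the least degree of a monomial on which $\alpha$ is nonzero, with $\deg0=\infty$. Let $Z$ be the set of characters with $\min\{\deg\alpha,\deg\beta\}=0$. The NOT gates on $y$ and $y'$ show that $\nu(Z)\le d$.

Split the other nontrivial characters into $E_<,E_=,E_>$ by comparing $\deg\alpha$ with $\deg\beta$. Write $\nu_<,\nu_=,\nu_>$ for the corresponding norms. We bound the whole nontrivial component of $w$, so by symmetry we may assume $\nu_>\le\nu_<$.

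Adding $\alpha$ to $\beta$ maps $E_<$ into $E_=$. Hence $\nu_<\le\nu_=+d$.

On $E_<\cup E_=$, choose a variable $z_i$, depending only on $\alpha$, from a least-degree monomial on which $\alpha$ is nonzero. Then $\deg(z_i\alpha)=\deg\alpha-1$. So adding $z_i\alpha$ to $\beta$ injects $E_<\cup E_=$ into $E_>\cup Z$. Minkowski's inequality over the 64 values of $i$ gives
$$\sqrt{\nu_<^2+\nu_=^2}\le\nu(E_>\cup Z)+8d\le\nu_>+9d.$$

Thus $\sqrt2(\nu_<-d)\le\nu_<+9d$, and so $\nu_>\le\nu_<\le26d$. The nontrivial component of $w$ has norm at most $2\nu_>+10d\le62d$. The average in the lemma is an orthogonal projection fixing the trivial component, so the result follows. ∎

Split the 128 bits into two halves. A Feistel round adds a uniformly random function of one half to the other. Its operator is a product of 64 commuting projections of the kind in Lemma 10. It therefore moves $w$ by at most $\sqrt{64}\cdot62d$. The operator $\Phi$ of three alternating Feistel rounds moves $w$ by at most $1488d$.

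Recall the Luby–Rackoff argument [LR]. After the first round, the $t$ updated halves are distinct except with probability $\binom t22^{-64}$. The second round then makes the other halves independent and uniform. They too are distinct except with that probability, and the third round randomizes the first halves.

Thus $\Delta(\Phi)\le3t^22^{-64}\le3/16$ for $t\le2^{30}$. The same holds for $\Phi^{\mathsf T}$, so the Schur test gives $\|\Phi\|_H\le3/16$.

For AES, Theorem 2(b) gives $1-\lambda\ge1/10496$. Together with (10), this yields
$$\tfrac{13}{16}\sqrt{1-\gamma}\le\|w-\Phi w\|\le1488\cdot1538\sqrt{10496\,\gamma}.$$
It follows that $\gamma\ge2^{-57}$. Substituting $r=2^{67}t$ in (11) gives $\Delta\le2^{-128}$. This completes the proof of Theorem 4. ∎
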